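# Four-Dimensional Range Reporting in Optimal Time Requires Superlinear Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the space needed for orthogonal range reporting in the cell probe model, and hence on the word RAM. Four-dimensional queries can be answered in optimal $O(\log n/\log\log n+k)$ time, where $n$ is the number of stored points and $k$ is the number of reported points. We prove that every data structure with this query time occupies $n(\log\log n)^{\Omega(1)}$ words. More generally, no linear-space data structure has query time $o(\log n)+O(k)$. Both statements hold for queries that are bounded on six sides.

To our knowledge, this is the first superlinear space lower bound for orthogonal range reporting that places no restriction on how points are encoded. The same bound holds for range skyline reporting in the plane. In six dimensions it improves to $n\log^{\Omega(1)}n$.

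## 1 Introduction

An orthogonal range reporting query specifies an axis-parallel box and asks for all points of a stored set that lie in it. Ideally a data structure would use $O(n)$ words, search as fast as possible, and then spend $O(1)$ time on each of the $k$ reported points. In this paper we show that these three goals are incompatible in four dimensions.

On a pointer machine such a conflict has long been known. Chazelle [6] proved that query time $\log^{O(1)}n+O(k)$ in $d$ dimensions requires $\Omega(n(\log n/\log\log n)^{d-1})$ space. This bound fails on the RAM, where most copies of a point can be shortened to a few bits and decoded on demand [5]. In the plane one obtains $O(\log\log n+k)$ time with $O(n\log^\varepsilon n)$ space [1], or $O((k+1)\log^\varepsilon n)$ time with linear space [4].

Call a query *$f$-sided* if it is given by $f$ inequalities. Nekrich [10] extended the decoding approach to 5-sided queries in four dimensions. He obtained $O(\log n+k)$ time with $O(n\log^\varepsilon n)$ space, and $O(\log^{1+\varepsilon}n+k\log^\varepsilon n)$ time with linear space. He later achieved $O(\log n/\log\log n+k)$ time for general four-dimensional queries with $n\log^{O(1)}n$ space [11]. Each of these data structures pays a superconstant factor either in space or per reported point.

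Previous lower bounds do not show that this payment is necessary. The $\Omega(\log\log n)$ query bound in the plane [14] and the $\Omega(\log n/\log\log n)$ query bound in four dimensions [13] are the same for all space usages between $n$ and $n\log^{O(1)}n$. They come from predecessor search and rectangle stabbing, and both of these problems have optimal linear-space solutions (see [15] for the latter).

The closest earlier work is by Grønlund and Larsen [7]. They proved a lower bound for *ball inheritance*, the problem of decoding a single point. Kempa and Kociumaka [8] recently transferred it to suffix arrays. As Grønlund and Larsen point out, their bound does not apply to range reporting itself, because a query might decode many points together.

We give a lower bound for range reporting itself. Suppose that a data structure uses $cn$ words, $c\ge2$, and answers four-dimensional 6-sided queries in time $t_0+\tau k$. We prove that
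$$\tau\log(c\tau)=\Omega\left(\log\frac{\log n}{t_0}\right).$$
Table 1 lists the consequences for constant $\tau$, together with our other results. The planar problem of [7] and the 5-sided problem of [10] are not settled by our method; see Section 6.

| Query type | Query time | Known space | New lower bound |
|---|---|---|---|
| 4-D 6-sided | $O(\log n/\log\log n+k)$ | $n\log^{O(1)}n$ [11] | $n(\log\log n)^{\Omega(1)}$ |
| 4-D 6-sided | $o(\log n)+O(k)$ | $n\log^{O(1)}n$ [11] | $\omega(n)$ |
| 2-D skyline | $O(\log n/\log\log n+k)$ | $O(n\log^\varepsilon n)$ [3] | $n(\log\log n)^{\Omega(1)}$ |
| 6-D 8-sided | $O(\log n/\log\log n+k)$ | $O(n^{1+\varepsilon})$ | $n\log^{\Omega(1)}n$ |

*Table 1: Space in words. In each row, the only earlier cell probe space bound that we know of is the trivial $\Omega(n)$.*

Our hard instance combines ball inheritance with the rectangle stabbing instance of Pătraşcu [13]. Every point is then reported by a very large family of queries. The main new step, in Section 3, uses this family to undo any batching. We reveal a small random set of memory cells, as in cell sampling [12, 9]. We show that a typical point is reported by *some* query that makes only $O(\tau)$ probes outside the revealed cells, although that query makes many probes in total. The division of probes into a small core and a dispersed remainder resembles the method of [2].

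In Section 4 we use these short probe sequences to compress the input below its entropy. That section follows the probe elimination idea of [7]. Section 5 contains the geometric reductions.

We work in the cell probe model [16]. Memory consists of cells of $w$ bits, and an address fits in one cell. For geometric problems $w=\Theta(\log n)$. Preprocessing is unrestricted, so it may choose and store hash functions. The query algorithm is deterministic and adaptive, and it pays only for the cells that it reads. We assume that it never reads a cell twice. Our lower bounds hold for points in rank space. Logarithms are binary, and $[m]=\{0,\dots,m-1\}$.

## 2 Preliminaries

Fix integers $h\ge1$ and $R\ge2$, and put $B=R^2$. Fix also a finite set $\Sigma$ and a power of two $D$ with
$$\log D\ge\log^4(Rh).\tag{1}$$

**Tiles.** Let $M=B^{h-1}$, and let $\Omega$ be the set of pairs $(\alpha,\beta)$ of strings in $[B]^{h-1}$. For $i\in[h]$, a *tile of type $i$* is a subset of $\Omega$ obtained by fixing the first $i$ digits of $\alpha$ and the first $h-1-i$ digits of $\beta$. Let $\Gamma$ be the set of all $hM$ tiles.

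Every tile has $M$ elements, and the tiles of each type partition $\Omega$. Two tiles of types $i$ and $i'$ share at most $MB^{-|i-i'|}$ elements.

**Routings.** A *ball* is a triple $(\sigma,x,y)$ with $\sigma\in\Sigma$ and $x,y\in[D]^{R-1}$. For $1\le j\le R$, its *slot on level $j$* is
$$(j,\ \sigma,\ x_1,\dots,x_{j-1},\ y_j,\dots,y_{R-1}).$$
Each level has $N=|\Sigma|D^{R-1}$ possible slots. A *routing* is a set of $N$ balls such that every slot is occupied by exactly one ball.

A ball passes from level $m+1$ to level $m$ by replacing the digit $x_m$ with $y_m$. A routing is therefore the same as a choice of one permutation of $[D]$ for each $m$, each $\sigma$, and each setting of the other $R-2$ digits. The number of routings is
$$(D!)^{N(R-1)/D}\ge(D/e)^{N(R-1)}.\tag{2}$$

**Batched Decoding.** Suppose that the $NR$ slots are partitioned into *groups*, and that the slots of each group are identified with the tiles of $\Gamma$. These choices are arbitrary but do not depend on the routing.

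In the *batched decoding problem* we store a routing. A query specifies a group and an element $\omega\in\Omega$. It asks for the balls in the $h$ slots of that group whose tiles contain $\omega$. We treat a slot as the set of the $M$ queries that ask for it.

**Parameters.** In Sections 3 and 4 we consider a data structure for batched decoding that has $cN$ cells and makes at most $\tau h$ probes per query. Here $c\ge2$, $\tau\ge1$, and $w\le\kappa R\log D$ for a constant $\kappa\ge1$. Put
$$T=\lceil400\tau\rceil,\qquad p=1/\lceil10^5\kappa cT\rceil,\qquad g=T/p,\qquad A=100gT.$$
We assume, for a contradiction, that $R>(c\tau)^{C\tau}$, where $C$ is a sufficiently large constant depending on $\kappa$. Since $A=O(\kappa c\tau^3)$, this gives
$$R\ge A^{T+1}\quad\text{and}\quad\tau\le\log R.\tag{3}$$
In particular $R\ge100Tp^{-T}$ and $R\ge1000\kappa T$, and $R$ exceeds any prescribed constant.

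## 3 From Batches to Single Slots

Fix a routing. This fixes the memory and the probes of every query.

**Popular Cells.** Within a given group, let $\Omega_a$ be the set of queries that probe the cell $a$. A cell is *popular* if $|\Omega_a|>BM$ in some group. In each group $\sum_a|\Omega_a|\le\tau hM^2$, so the group makes at most $\tau|\Gamma|/B$ cells popular. There are $NR/|\Gamma|$ groups. Hence at most $\tau N/R$ cells are popular.

**Densities.** The *density* of a cell $a$ in a slot $v$ is the fraction of the queries of $v$ that probe $a$. Consider a query $\omega$ and a type $i$, and let $v$ be the slot of type $i$ that $\omega$ asks for. The pair $(\omega,i)$ is *good* if the following holds for every integer $m\ge1$: at most $Tm$ of the unpopular cells probed by $\omega$ have density at least $B^{-m}$ in $v$.

**Lemma 1.** *In every group at least $9/10$ of the pairs $(\omega,i)$ are good.*

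*Proof.* Fix an unpopular cell $a$ and an integer $m\ge1$. Call a tile *dense* if $a$ has density at least $B^{-m}$ in it. Let $n_i$ be the number of dense tiles of type $i$, and let $U_i$ be the part of $\Omega_a$ that they cover. Then $n_iB^{-m}M\le|U_i|\le BM$. It follows that
$$|U_i\cap U_{i'}|\le n_in_{i'}MB^{-|i-i'|}\le|U_i|\,B^{2m+1-|i-i'|}.$$
Let $U_i'$ consist of the elements of $U_i$ that also lie in some $U_{i'}$ with $|i-i'|\ge5m$. Summing over these $i'$ gives
$$|U_i'|\le4B^{1-3m}|U_i|\le B^{-m}|U_i|.$$
A query lies in $U_i\setminus U_i'$ for at most $5m$ values of $i$, because any two such values differ by less than $5m$. Since $|U_i|\le2|U_i\setminus U_i'|$, we obtain
$$\sum_i|U_i|\le10m|\Omega_a|\qquad\text{and}\qquad\sum_i|U_i'|\le10mB^{-m}|\Omega_a|.$$
Call $(\omega,i)$ *exceptional* if $\omega\in U_i'$ for some $a$ and $m$. Summing over $a$ and $m$, we find at most $40\tau h|\Omega|/B\le h|\Omega|/20$ exceptional pairs.

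Now fix $\omega$. To each unpopular cell $a$ probed by $\omega$ assign a *center*: the type of a tile in which $a$ has the largest density, among the $h$ tiles containing $\omega$. There are at most $\tau h$ centers, counted with multiplicity.

Suppose that $(\omega,i)$ is neither good nor exceptional. For some $m$, more than $Tm$ of these cells have density at least $B^{-m}$ in the tile of type $i$. Since the pair is not exceptional, all their centers are at distance less than $5m$ from $i$. Thus $i$ lies in an interval $I$ of integers that contains more than $T|I|/10$ centers.

Choose a minimal family of such intervals that covers all these types $i$. No integer lies in three of its intervals, so their total length is at most $20\tau h/T\le h/20$. Together with the exceptional pairs, this accounts for at most $1/10$ of all pairs. ∎

A slot $v$ of type $i$ is *good* if the set $G=\{\omega\in v:(\omega,i)\text{ is good}\}$ has at least $M/2$ elements. By Lemma 1, at least $4/5$ of all slots are good.

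**Sampling.** Let $W_0$ contain each cell independently with probability $p$. Fix a good slot $v$. An unpopular cell is *heavy* if its density in $v$ is at least $1/B$, and *light* otherwise. A query $\omega\in G$ probes at most $T$ heavy cells. Let $\Lambda(\omega)$ be the set of light cells that it probes, and define
$$Z=\frac1M\sum_{\omega\in G}p^{-|\Lambda(\omega)|}\,\mathbf 1[\Lambda(\omega)\subseteq W_0].$$

**Lemma 2.** $\Pr[Z<1/4]\le0.02$.

*Proof.* We have $\mathbb E Z=|G|/M\ge1/2$ and
$$\operatorname{Var}Z=\frac1{M^2}\sum_{\omega,\omega'\in G}\left(p^{-|\Lambda(\omega)\cap\Lambda(\omega')|}-1\right).$$
Fix $\omega$, and consider an $\omega'$ for which the intersection is nonempty. The smallest density of a cell in the intersection lies in $[B^{-m},B^{1-m})$ for some $m\ge2$. Since $\omega\in G$, the intersection then has at most $Tm$ cells.

For a given $m$ there are at most $Tm\,B^{1-m}M$ such queries $\omega'$. Indeed, each of them probes one of at most $Tm$ cells, and each of these cells has density below $B^{1-m}$. For $m\ge2$ we have $B^{1-m}\le R^{-m}$. Therefore
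$$\operatorname{Var}Z\le\sum_{m\ge2}Tm\left(\frac{p^{-T}}R\right)^m\le\sum_{m\ge2}Tm(100T)^{-m}<\frac1{1000}.$$
The lemma follows from Chebyshev's inequality. ∎

**Locating the Heavy Cells.** If $Z>0$, then some query of $v$ reads only popular cells, cells of $W_0$, and at most $T$ other cells. Next we show that these other cells have short descriptions.

Consider a decoder that is given the list of popular cells and the list $W_0$, with addresses and contents. We say that a slot $v$ is *served* if there are cells $a_1,\dots,a_r$ with $r\le T$, and an advice string of $O(\log^3(Rh))$ bits, with two properties:

- From the advice and the contents of $a_1,\dots,a_{q-1}$, the decoder can compute the address $a_q$.
- From the advice and the contents of $a_1,\dots,a_r$, it can compute the ball in $v$.

The decoder uses the fixed procedure described in the next proof.

**Lemma 3.** *There is a set $W_0$ of at most $100pcN$ cells for which at least half of all slots are served.*

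*Proof.* We first show that a good slot $v$ is served with probability at least $0.95$. The densities in $v$ sum to at most $\tau h$, so at most $\tau hB$ cells are heavy. Hence there are at most $F=(2\tau hB)^T$ sequences of at most $T$ heavy cells.

Let $H$ be a set of at most $T$ heavy cells. If $\omega\in v$ probes $a$, let $E_H(\omega,a)$ be the set of cells that $\omega$ probes before $a$ and that are neither popular nor in $H$. Define
$$\phi_H(a)=\frac1M\sum_{\omega\in v:\ \omega\text{ probes }a}p^{-|E_H(\omega,a)|}\,\mathbf 1[E_H(\omega,a)\subseteq W_0].$$
A decoder that knows the cells of $H$ can compute all values $\phi_H(a)$. It simulates each query of $v$ until the query requests an unknown cell. For each $H$ we have $\mathbb E\sum_a\phi_H(a)\le\tau h$. By Markov's inequality, with probability at least $0.98$,
$$\sum_H\sum_a\phi_H(a)\le50F\tau h.\tag{4}$$

If $\omega\in G$ probes the heavy cells $a_1,\dots,a_r$ in this order, call the pairs $(\{a_1,\dots,a_{q-1}\},a_q)$ its *steps*. There are at most $F$ possible steps. A step $(H,a)$ is *faint* if $\phi_H(a)\le\theta$, where $\theta=1/(400F)$.

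Fix a step $(H,a)$, and let $\mathcal E$ be the event that it is faint. Adding cells to $W_0$ cannot decrease $\phi_H(a)$, so $\mathcal E$ is a decreasing event. Every $\omega\in G$ with this step satisfies $E_H(\omega,a)\subseteq\Lambda(\omega)$. The expected contribution of these queries to $Z\cdot\mathbf 1[\mathcal E]$ is therefore
$$\frac1M\sum_\omega\Pr[\mathcal E\mid\Lambda(\omega)\subseteq W_0]\le\frac1M\sum_\omega\Pr[\mathcal E\mid E_H(\omega,a)\subseteq W_0]\le\mathbb E\big[\phi_H(a)\mathbf 1[\mathcal E]\big]\le\theta.$$
Let $Z'$ be the part of $Z$ contributed by queries that have a faint step. Then $\mathbb EZ'\le F\theta$, so $\Pr[Z'\ge1/4]\le0.01$.

With probability at least $0.95$, both (4) and $Z\ge1/4>Z'$ hold. In that case some $\omega\in G$ has $\Lambda(\omega)\subseteq W_0$ and no faint step. Let $a_1,\dots,a_r$ be its heavy cells. The advice consists of $r$ and, for each step $(H,a_q)$, the position of $a_q$ in the sorted list $\{a:\phi_H(a)>\theta\}$.

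By (4), each list has at most $20000F^2\tau h$ entries. The advice thus has $O(T\log F)$ bits, which is $O(\log^3(Rh))$ by (3). Once the contents of $a_1,\dots,a_r$ are known, the decoder can run at least one query of $v$ to completion. Its answer contains the ball in $v$.

The expected fraction of served slots is at least $0.8\cdot0.95=0.76$. So at least half of the slots are served with probability at least $0.52$. Since $|W_0|\le100pcN$ with probability at least $0.99$, some $W_0$ has both properties. ∎

## 4 Compressing a Routing

Fix the set $W_0$ and the advice strings of Lemma 3.

**Trails.** The *trail* of a served slot is its sequence $a_1,\dots,a_r$, followed by $T+1-r$ copies of its ball. A cell is *crowded* if it occurs in more than $R^2$ trails. At most $TN/R$ cells are crowded.

Choose independent sets $W_1,\dots,W_T$, each containing every cell independently with probability $p$. An entry of a trail is *visible* if every earlier cell of the trail is crowded or belongs to $W_1\cup\dots\cup W_T$. If we also give the decoder these cells and all advice strings, then it can compute all visible entries.

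Two slots are *linked* if the same ball, or the same uncrowded cell, is visible in both trails. A slot is linked to at most $(T+1)R^2$ others, and the decoder can list them.

For a ball $b$, an index $m$ is *covered* if the slots of $b$ on some levels $j\le m$ and $j'>m$ are linked. We will see that the digit $y_m$ of $b$ is then cheap to describe.

**Lemma 4.** *The sets $W_1,\dots,W_T$ can be chosen with total size at most $100TpcN$, so that at least $NR/4$ pairs $(b,m)$ are covered.*

*Proof.* Fix a ball $b$. A served slot of $b$ is *$r$-alive* if, for each $q\le r$, the $q$-th entry of its trail is a ball, a crowded cell, or a cell of $W_q$. The $(r+1)$-st entry of an $r$-alive slot is visible.

Divide the levels $1,\dots,R$ into consecutive *$r$-blocks* of length $A^r$, the last of which may be shorter. For $0\le r\le T$, let $Y_r$ be the union of the $r$-blocks that contain an $r$-alive slot of $b$. Put $Y_{T+1}=\emptyset$. An index is *lost in round $r$* if it belongs to $Y_r\setminus Y_{r+1}$ and is not covered. The set $Y_0$ consists of the levels on which the slot of $b$ is served. Each of them is either covered or lost in some round.

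Condition on $W_1,\dots,W_r$ and consider one $(r+1)$-block. From each of its $r$-blocks that lies in $Y_r$, select an $r$-alive slot. Look at the $(r+1)$-st entries of the selected trails. For $r<T$ there are three cases.

1. Some entry is a ball or a crowded cell. Then the whole $(r+1)$-block lies in $Y_{r+1}$.
2. The entries include at least $g$ distinct cells. Then the block lies in $Y_{r+1}$ except with probability at most $(1-p)^g\le e^{-T}$.
3. The entries are uncrowded cells, fewer than $g$ of them distinct. For each of these cells, set aside the first and the last $r$-block whose selected entry is that cell. Every other $r$-block with a selected slot lies strictly between two linked slots of $b$, so all its indices are covered. Thus at most $2gA^r$ indices are lost.

For $r=T$ every entry equals $b$, and the argument of the third case applies.

By (3), there are at most $2R/A^{r+1}$ blocks of order $r+1$. So the expected number of indices lost in one round is at most $R(e^{-T}+4g/A)$. Over all $T+1$ rounds this is less than $R/10$.

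Summing over the balls, the expected number of covered pairs is at least $NR/2-NR/10$. This number never exceeds $NR$, so it is at least $NR/4$ with probability at least $1/5$. The size bound fails with probability at most $1/100$. ∎

**The Encoding.** We encode the routing in three parts.

The first part lists the popular cells, $W_0$, the crowded cells, and $W_1\cup\dots\cup W_T$, with addresses and contents. These lists have at most
$$2TN/R+200TpcN\le N/(250\kappa)$$
entries, each of $2w\le2\kappa R\log D$ bits. Including the list lengths, this part takes at most $(NR/100)\log D$ bits.

The second part marks the served slots and gives their advice. It takes $O(NR\log^3(Rh))$ bits. After reading it, the decoder knows which slots are linked.

The third part goes through $m=R-1,\dots,1$. For each slot on level $m+1$, it describes the digit $y_m$ of the ball $b$ in that slot. At this point the decoder knows the permutations between all higher levels, so it knows the slots of $b$ on every level $j'>m$. We write one bit saying whether $(b,m)$ is covered.

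- If it is not covered, we write $y_m$ using $\log D$ bits.
- If it is covered, we write the level $j'$ from the definition and the position of the slot on level $j\le m$ among those linked to the slot on level $j'$. This takes $O(\log R)$ bits. The name of the slot on level $j$ contains $y_m$.

The decoder thus recovers all permutations, and hence the routing. By Lemma 4, the total length is at most
$$N(R-1)\log D-\left(\tfrac14-\tfrac1{100}\right)NR\log D+O(NR\log^3(Rh)).$$
By (1), and because $R$ is large, this is less than $N(R-1)\log(D/e)-1$. Every routing has such an encoding, which contradicts (2). We have proved the following result.

**Theorem 5.** *For every $\kappa\ge1$ there is a constant $C$ with the following property. Suppose that (1) holds and that $w\le\kappa R\log D$. If batched decoding can be solved with $cN$ cells and $\tau h$ probes per query, where $c\ge2$ and $\tau\ge1$, then $R\le(c\tau)^{C\tau}$.*

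## 5 Lower Bounds for Range Reporting

In this section a data structure stores $n$ points in $cn$ cells and makes at most $t_0+\tau k$ probes per query. We assume that $c\ge2$, $\tau\ge1$, and $1\le t_0\le\log n$. All three parameters may depend on $n$.

Put $\rho=(\log n)/t_0$ and $h=\lceil t_0\rceil$. A query that reports $h$ points makes at most $2\tau h$ probes. We may assume that $\rho$ exceeds a large constant, since the bounds below are trivial otherwise.

Each reduction chooses some $R\le\sqrt{\log n}$ and sets $\log D=\lfloor(\log n)/(2R)\rfloor$. Then (1) holds for large $n$, we have $w=O(R\log D)$, and $D^{R-1}\le\sqrt n$. Also $\log|\Gamma|\le3h\log R\le6t_0\log R$.

We read $\alpha$ and $\beta$ as base-$B$ integers, so that a tile $s$ is a rectangle $[l_1(s),r_1(s)]\times[l_2(s),r_2(s)]$. We order the tiles lexicographically by $(\mathrm{type}(s),l_1(s),l_2(s))$. Point coordinates will be tuples, which are also compared lexicographically.

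**Four Dimensions.** Let $R=\lfloor\sqrt\rho\rfloor$, so that $|\Gamma|^R\le\sqrt n$. Put $\Sigma=[K]\times\Gamma^R$, where $K$ is the largest integer for which $N\le n$. Then $N>n/2$.

Write $\sigma=(u,s_1,\dots,s_R)$. Two slots on level $j$ belong to the same group if they differ only in $s_j$. The tile of such a slot is $s_j$. We map a ball $(\sigma,x,y)$ to the point with coordinates
$$
\begin{aligned}
z_1&=(u;\ l_1(s_1),s_1,x_1;\ \dots;\ l_1(s_{R-1}),s_{R-1},x_{R-1};\ l_1(s_R),s_R),\\
z_2&=(u;\ r_1(s_1),s_1,x_1;\ \dots;\ r_1(s_{R-1}),s_{R-1},x_{R-1};\ r_1(s_R),s_R),\\
z_3&=(u;\ l_2(s_R),s_R,y_{R-1};\ \dots;\ l_2(s_2),s_2,y_1;\ l_2(s_1),s_1),\\
z_4&=(u;\ r_2(s_R),s_R,y_{R-1};\ \dots;\ r_2(s_2),s_2,y_1;\ r_2(s_1),s_1).
\end{aligned}
$$
In any routing, each pair $(\sigma,x)$ occurs exactly once, and so does each pair $(\sigma,y)$. Hence the set of values of each coordinate does not depend on the routing. We can therefore translate to and from rank space without probes. We add $n-N$ fixed points that are larger in every coordinate.

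Consider a decoding query $(\alpha,\beta)$ in a group on level $j$. The group determines $u$, all $s_i$ with $i\ne j$, the digits $x_1,\dots,x_{j-1}$, and the digits $y_j,\dots,y_{R-1}$. We form a box from three requirements.

- The entries of $z_1$ before $l_1(s_j)$ agree with the group, and $l_1(s_j)\le\alpha$. This restricts $z_1$ to an interval.
- The entries of $z_3$ before $l_2(s_j)$ agree with the group, and $l_2(s_j)\le\beta$. This restricts $z_3$ to an interval.
- We have $r_1(s_j)\ge\alpha$ and $r_2(s_j)\ge\beta$. The first two requirements already fix all earlier entries of $z_2$ and $z_4$. So this takes one inequality on $z_2$ and one on $z_4$.

The box is 6-sided, and it contains exactly the $h$ requested balls. The coordinates of a reported point determine its ball. Thus we solve batched decoding with at most $2cN$ cells and $2\tau h$ probes. By Theorem 5, $R\le(4c\tau)^{2C\tau}$. This is our main result.

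**Theorem 6.** *If a data structure with $cn$ words answers four-dimensional 6-sided range reporting queries in $t_0+\tau k$ probes, then*
$$\tau\log(c\tau)=\Omega\left(\log\frac{\log n}{t_0}\right).$$
*In particular, query time $o(\log n)+O(k)$ requires $\omega(n)$ words, and query time $O(\log n/\log\log n+k)$ requires $n(\log\log n)^{\Omega(1)}$ words.*

An $f$-sided query becomes an $f$-dimensional dominance query if we give each inequality its own coordinate. So Theorem 6 also holds for six-dimensional dominance reporting.

**Planar Skylines.** A range skyline query reports those points of a rectangle that are not dominated by another point of the rectangle. Brodal and Larsen [3] used butterfly instances to prove a lower bound for skyline counting, and we use the tiles in a similar way.

Keep the parameters and groups above, but use only the coordinates $z_1$ and $z_3$. Replace each entry $l_1(s)$ by $(l_1(s),\mathrm{type}(s))$, and each entry $l_2(s)$ by $(l_2(s),-\mathrm{type}(s))$. The first two requirements define a rectangle. It contains one point for each tile $s$ with $l_1(s)\le\alpha$ and $l_2(s)\le\beta$.

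Among these points of any one type, the point whose tile contains $(\alpha,\beta)$ dominates the others. Along the $h$ points obtained in this way, $z_1$ strictly increases with the type and $z_3$ strictly decreases. Hence they form the skyline, and Theorem 5 applies as before.

**Theorem 7.** *The bounds of Theorem 6 hold for range skyline reporting in the plane.*

**Six Dimensions.** With two more coordinates a ball can use the same tile on all levels, which allows a much larger $R$. Let
$$R=\left\lfloor\min\{2^{\rho/12},\sqrt{\log n}\}\right\rfloor,$$
so that $|\Gamma|\le\sqrt n$. Put $\Sigma=[K]\times\Gamma$, with $K$ chosen as before. Two slots on the same level belong to the same group if they differ only in the tile. Map the ball $((u,s),x,y)$ to
$$\big(l_1(s),\ r_1(s),\ l_2(s),\ r_2(s),\ (u,x_1,\dots,x_{R-1}),\ (y_{R-1},\dots,y_1)\big).$$
Break ties by $(\sigma,x)$ in the first five coordinates and by $\sigma$ in the last. The sets of coordinate values are again independent of the routing, and we pad to $n$ points as before.

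Four inequalities express that $s$ contains $(\alpha,\beta)$. Two intervals fix $(u,x_1,\dots,x_{j-1})$ and $(y_{R-1},\dots,y_j)$. The resulting 8-sided box contains exactly the requested balls. Theorem 5 gives the following.

**Theorem 8.** *For six-dimensional 8-sided range reporting, and for eight-dimensional dominance reporting,*
$$\tau\log(c\tau)=\Omega\left(\min\left\{\frac{\log n}{t_0},\ \log\log n\right\}\right).$$
*If $t_0=O(\log n/\log\log n)$, then constant $\tau$ requires $n\log^{\Omega(1)}n$ words, and linear space requires $\tau=\Omega(\log\log n/\log\log\log n)$.*

## 6 Conclusions

We have shown that four-dimensional range reporting cannot have both linear space and optimal query time, however the points are encoded and however their decoding is batched. The exact space complexity remains open. Our lower bound of $n(\log\log n)^{\Omega(1)}$ is far below the upper bound of $n\log^{O(1)}n$.

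Our proof needs about $\log B$ fresh bits in the query for every reported point. A box in rank space is described by $O(\log n)$ bits. For this reason the method gives no superlinear bound for query time $O(\log n+k)$.

The four-dimensional construction also uses six sides, one more than the data structures of [10] support. Whether optimal query time forces superlinear space for 5-sided queries, or for ordinary range reporting in the plane, remains open.
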